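\documentclass[12pt]{amsart}
\usepackage{amssymb,amsthm,a4wide}
\newcommand{\area}{\operatorname{area}}
\newcommand{\avg}{\operatorname{avg}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\dvol}{\operatorname{dvol}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Rm}{\operatorname{Rm}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\E}{{\mathcal E}}
\newcommand{\F}{{\mathcal F}}
\newcommand{\e}{{\mathfrak e}}
\newcommand{\n}{{\mathfrak n}}
\newcommand{\hg}{\widehat{g}}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{definition}[equation]{Definition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
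\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\begin{document}

\title{Convergence and rigidity of type-III Einstein flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the future behavior of an expanding vacuum spacetime with a CMC
foliation by closed three-manifolds, under scale invariant bounds on the
curvature (type-III) and the diameter. The manifold must be aspherical, and
the rescalings of the universal cover converge, without passing to a
subsequence. The limit is flat and depends only on the Thurston type, unless
the spacetime is itself a quotient of a nonflat Kasner solution or of a
Taub-nil solution.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

We study the late time geometry of a spatially compact vacuum spacetime, once
its expansion has been scaled away. The setting is as follows.
\begin{enumerate}
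\item $X$ is a closed connected three-manifold.
\item $-L^2dt^2+h(t)$ is a smooth Ricci-flat metric on $[t_0,\infty)\times X$,
with $t_0>0$.
\item The time-$t$ slice is expanding, with constant mean curvature $H=-3/t$.
\end{enumerate}
In the terminology of Lott \cite{L18}, these data form an expanding CMC
Einstein flow $\E$. Its rescaling $\E_s$ has lapse $L(su)$ and spatial metric
$s^{-2}h(su)$ at time $u$. The flow is \emph{type-III} if
\begin{equation}\label{III}
|\Rm|_T\le C_0t^{-2},
\end{equation}
where the spacetime curvature is measured in an orthonormal frame containing
the unit normal $T$. We also consider the bound
\begin{equation}\label{diam}
\diam(X,h(t))\le Dt.
\end{equation}

Assume (\ref{III}) and (\ref{diam}). Anderson showed that if the rescaled
slices do not collapse then $\E_s$ approaches a flat cone over a hyperbolic
manifold \cite{A01}. Lott treated the collapsing case, for aspherical $X$, by
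taking limits on \'etale groupoids \cite[Theorems 1.4--1.6]{L18}. He found
\emph{some} sequence of rescalings that approaches a flat solution or a Kasner
solution. When the limit has an orbit space of dimension one or two, his
result is conditional. It assumes that the limit has a second foliation,
equiareal in the first case and CMC for a conformally changed metric in the
second, that is quantitatively comparable to the given one.

We remove these assumptions and the asphericity, we prove that the whole
family of rescalings converges, and we identify the limit.

\subsection{Results}

The model solutions are
\begin{enumerate}
\item the Milne solution $-du^2+u^2g_{H^3}$,
\item the Bianchi-III flat solution $\frac49(-du^2+u^2g_{H^2})+dx^2$, and
\item the Kasner solutions $-\frac19du^2+\sum_{i=1}^3u^{2p_i}dx_i^2$, where
$\sum p_i=\sum p_i^2=1$.
\end{enumerate}
The Kasner solution with exponents $(1,0,0)$ is called Taub-flat; the other
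Kasner solutions are not flat. A Taub-nil solution is a vacuum solution whose
slices are left-invariant metrics on the Heisenberg group. We call $\E$
\emph{exceptional} if its lift $\widetilde\E$ to the universal cover is a
nonflat Kasner solution or a Taub-nil solution, with its homogeneous slices.

\begin{theorem}\label{main}
Let $\E$ satisfy (\ref{III}) and (\ref{diam}). Then $X$ is aspherical and has
a single Thurston type. As $s\to\infty$, with arbitrary basepoints,
$\widetilde\E_s$ converges in the pointed weak $W^{2,p}$-topology and the
pointed $C^{1,\alpha}$-topology. The limit is
\begin{enumerate}
\item the Milne solution, if $X$ has type $H^3$;
\item the Bianchi-III flat solution, if $X$ has type $H^2\times\R$ or
$\widetilde{\SL(2,\R)}$;
\item the Taub-flat solution, if $X$ has type $\R^3$, $Nil$ or $Sol$ and $\E$
is not exceptional;
\item a nonflat Kasner solution, if $\E$ is exceptional.
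\end{enumerate}
\end{theorem}

In particular, a nonflat limit occurs only when the original spacetime is
exactly locally homogeneous. This comes from the next theorem, which does not
assume (\ref{diam}). Let $k=\frac{1}{2L}\partial_th$ be the expansion tensor
and put $\theta=\Tr k=3/t$.

\begin{theorem}\label{rigid}
Given $X$, $C_0<\infty$ and $\nu_0>0$, there is an $\epsilon_0>0$ with the
following property. Suppose that $\E$ satisfies (\ref{III}) and that at a
single time $t$,
\[
\diam(X,h(t))\le\epsilon_0t\qquad\text{and}\qquad k\le(1-\nu_0)\,\theta h .
\]
Then $\E$ is exceptional.
\end{theorem}

Lott asked whether a Taub-nil solution can arise as a rescaling limit
\cite[end of Subsection 3.2]{L18}. It cannot; see Corollary \ref{dzero}.

We do not remove the diameter bound from Theorem \ref{main}, although it is
only needed on long time intervals (Remark \ref{long}). The theorem concerns
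the universal cover. In case (2), for example, we do not claim that the
hyperbolic structure on the base of $X$ converges.

\subsection{Comparison with earlier work}

Theorem \ref{main} is the analog for the Einstein flow of Lott's theorem on
type-III Ricci flows with a diameter bound \cite{L10}; see \cite{L26} for
recent refinements on the Ricci flow side. The obstacle to such an analog,
as explained in \cite[Subsection 1.2]{L18}, was the lack of unconditional
information about the limit flows. Inhomogeneous Gowdy spacetimes were
expected to have flat rescaling limits \cite[Section 3]{L18b}. The bound
(\ref{III}) is a real restriction: it fails for general Bianchi VIII solutions
\cite{R06}.

We take the compactness theory and the reduced equations from \cite{L18}. A
limit flow exists for all $u\in(0,\infty)$, and we classify it by looking
toward $u=0$. For this we need monotonic quantities that can be evaluated on
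the given slices.

For a one dimensional orbit space we use the $L^1$-norm of the null
derivatives of a wave map. The wave map, and estimates for the squares of its
null derivatives, are familiar from \cite{BCIM}. That the orbit area has a
timelike gradient goes back to \cite{Ch,Ren}.

For a two dimensional orbit space we use the reduction to an Einstein-wave map
system, as in \cite{CB,CBM,L18}. In place of a CMC foliation of the reduced
spacetime, we use a version of its cosmological time \cite{AGH} and Lorentzian
volume comparison \cite{TG}. To handle the low regularity we borrow a
smoothing argument from \cite{Graf}, and the ellipticity of the
$p$-d'Alembertian from \cite{BGMOS}.

Theorem \ref{rigid} expresses the fact that, on a small and nonflat
background, the curvature of a gravitational wave decays more slowly than
$t^{-2}$. The proof combines the Bel-Robinson energy \cite{AM}, compensated
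compactness \cite{Tar} and expansion-normalized variables \cite{WE}.

\subsection{Structure of the paper}

Section \ref{s2} recalls the properties of limit flows. Sections \ref{s3},
\ref{s4} and \ref{s5} treat orbit spaces of dimension zero, one and two.
Theorem \ref{rigid} is proved in Section \ref{s3} and Theorem \ref{main} in
Section \ref{s6}.

\subsection{Conventions}

Statements about $W^{j,p}$ and $C^{j,\alpha}$ hold for all $p<\infty$ and all
$\alpha\in(0,1)$. We pass to the orientation cover of $X$ if necessary; the
Thurston type refers to this cover. The letters $C$ and $c$ denote positive
constants, and $a\asymp b$ means $ca\le b\le Ca$. Numbers in references to
\cite{L18} follow the arXiv version dated April 17, 2018.

\section{Limit flows}\label{s2}

This section lists the known facts that we use. Fix a type-III flow $\E$. The
vacuum equations are
\begin{equation}\label{ein}
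\begin{gathered}
\partial_th=2Lk,\qquad \partial_tk=L(2k^2-\theta k-\Ric_h)+\nabla^2L,\\
R_h=|k|^2-\theta^2,\qquad \dv k=0,\qquad \triangle L=|k|^2L-3t^{-2}.
\end{gathered}
\end{equation}
By \cite[Proposition 2.2]{A01} and \cite[Subsection 2.3]{L18}, there is a $C$
depending only on $C_0$ with
\begin{equation}\label{bounds}
t|k|+t^2|\Rm_h|+t|\nabla L|\le C,\qquad C^{-1}\le L\le1 .
\end{equation}

\subsection{Compactness}

Every sequence $\E_{s_i}$ with $s_i\to\infty$ subconverges, weakly in
$W^{2,p}$ and in $C^{1,\alpha}$, to a CMC Einstein flow on an \'etale
groupoid, defined for $u\in(0,\infty)$ \cite[Corollary 3.4]{L18}. The limit
satisfies (\ref{ein}) and (\ref{bounds}) almost everywhere.

Fix $D$. Let $\Omega$ be the set of those limits whose time-$u$ orbit space
has diameter at most $Du$, for all $u$. It is invariant under $\F\mapsto\F_s$
for all $s>0$. By a diagonal argument, it is sequentially compact. A
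\emph{past limit} of $\F\in\Omega$ is a limit of $\F_{s_i}$ with $s_i\to0$,
and a \emph{future limit} is one with $s_i\to\infty$. Both lie in $\Omega$. We
say that $\F$ has the type of a model solution if it is locally isometric to
that solution by maps that preserve $u$.

\subsection{Symmetries}

Let $O$ be the orbit space of $\F\in\Omega$ and put $d=\dim O$. The following
facts come from the theory of collapse with bounded curvature \cite{CFG,Fuk},
in the form used in \cite[Sections 3 and 6]{L10} and \cite[Section 3]{L18}.

\smallskip\noindent(F1)
The time independent vector fields whose local flows belong to the groupoid
form a locally constant sheaf $\n$ of nilpotent Lie algebras, of dimension
$3-d$. They preserve $L$, $h$ and $k$. An \emph{axis} is a curve on which a
nonzero section of $\n$ vanishes. If $d=0$ then $\n$ acts locally simply
transitively. If $d=2$ then $O$ is an orbifold and there are no axes
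\cite[Proposition 11.5]{Fuk}. If $d=1$ then $O$ is a circle or an interval,
and each endpoint is a reflection point or the image of an axis.

\smallskip\noindent(F2)
If $d\in\{1,2\}$ then, away from axes, the spacetime metric has the local form
\[
g+G_{IJ}(dx^I+A^I)(dx^J+A^J),
\]
where $g$ is a Lorentzian metric on $B=(0,\infty)\times O$. Here $g$ and $G$
are in $W^{2,p}_{loc}$, the curvature $F=dA$ is in $W^{1,p}_{loc}$, and the
reduced vacuum equations \cite[(A.3)]{L18} hold. If there are no axes then the
holonomy of $\n$ has determinant $\pm1$, and $X$ is an orbifold bundle over
$O$ whose generic fiber is a circle or a flat surface.

\smallskip\noindent(F3)
Suppose that $\F_i\to\F$ in $\Omega$. Sections of $\n_i$ with bounded $1$-jets
subconverge in $C^1$ to sections of $\n$. If each $O_i$ has dimension
$d\in\{1,2\}$, with $d$-dimensional volume bounded below at $u=1$, and there
are no axes, then $O_i$ is diffeomorphic to $O$ for large $i$. In that case,
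after normalizing bases of $\n_i$, the fields $g_i$ and $G_i$ converge in
$C^1_{loc}$ and $F_i$ converges in $C^0_{loc}$.

\smallskip\noindent(F4)
If $d=3$ then $X$ is hyperbolic and $\F$ has Milne type \cite{A01},
\cite[Subsubsection 2.3.2]{L18}. Indeed, $t^{-3}\vol(X,h(t))$ is
nonincreasing, so it is constant on $\F$, and this characterizes cones
\cite{FM}.

\section{Zero dimensional orbit space}\label{s3}

In this section we prove Theorem \ref{rigid}. Subsection \ref{s31} introduces
a number $\e$ that measures the inhomogeneity of a slice of small diameter. In
Subsection \ref{s32} we show that the averaged geometry obeys the homogeneous
Einstein equations, up to errors controlled by $\e$. Subsection \ref{s33}
shows that $\e$ grows as long as the averaged geometry stays away from the
Taub-flat solution. Since $\e$ is bounded by (\ref{III}), it will have to
vanish. Constants in this section depend only on $C_0$ and $X$.

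\subsection{A harmonic coframe}\label{s31}

Put $\epsilon=\theta\diam(X,h)$ and suppose that it is small. By Gromov's
theorem \cite{Gro}, a finite cover of $X$ is a torus or a Heisenberg
nilmanifold. We replace $X$ by one such cover, which changes $\epsilon$ by a
bounded factor.

We use $v=\log\vol(X,h)$ as the time variable; it tends to infinity by
(\ref{bounds}). A dot or a prime denotes $\partial_v$. The corresponding lapse
is $\lambda=L/(\theta\avg L)$. When making estimates at a given time, we scale
the spacetime so that $\theta=1$ at that time. Norms $\|\cdot\|$ are
$L^2$-norms for the normalized volume measure. The Poincar\'e inequality gives
\begin{equation}\label{poin}
\|f-\avg f\|\le C\epsilon\|\nabla f\|\le C\epsilon^2\|\triangle f\|.
\end{equation}

Elliptic estimates will be made in harmonic coordinates on balls in tangent
spaces, using the exponential map. Let $\varrho\ge2\diam X$ be less than a
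small constant. By lifting short paths, a point has no more preimages in the
ball of radius $\varrho/2$ than any other point has in the ball of radius
$\varrho$. Hence it has at most $C\varrho^3/\vol X$ of them. So local
$L^2$-norms are controlled by $\|\cdot\|$, and the elliptic estimates are
uniform.

Let $W=W_{el}+iW_{mag}$ combine the electric and magnetic parts of the
spacetime curvature. It is a bounded traceless symmetric tensor, and
\begin{equation}\label{gc}
W_{el}=\Ric_h+\theta k-k^2,\qquad W_{mag}=\pm\curl k.
\end{equation}
With $\dv k=0$, this bounds $k$ in $W^{1,p}$, and so in $C^{1/2}$.

If $X$ is a torus, let $\omega^1,\omega^2,\omega^3$ be the harmonic
representatives of a fixed basis of $H^1(X;\R)$. In the Heisenberg case,
define $\omega^1,\omega^2$ in the same way. Then $\omega^1\wedge\omega^2$ is
exact, and we choose $\omega^3$ with $d\omega^3=\omega^1\wedge\omega^2$ and
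$d^*\omega^3=0$. We fix the harmonic part of $\omega^3$ by solving an ODE, so
that $\dot\omega^3$ is orthogonal to the harmonic forms. At a given time, let
$e^1,e^2,e^3$ be obtained from the $\omega^i$ by Gram-Schmidt
orthonormalization in $L^2$. By $\dot e^i$ we mean the same constant linear
combinations of the $\dot\omega^j$. We have $de^1=de^2=0$ and
$de^3=m\,e^1\wedge e^2$ for a constant $m$, which is zero for the torus.

\begin{lemma}\label{frame}
We have $|m|+|e^i|+|\nabla e^i|\le C$ and
$h^{ij}:=\langle e^i,e^j\rangle=\delta^{ij}+O(\epsilon)$.
\end{lemma}
\begin{proof}
Elliptic estimates bound the harmonic forms in $C^1$. Their pointwise inner
products are therefore within $O(\epsilon)$ of their averages. In the
Heisenberg case,
$m\|e^1\wedge e^2\|^2=\avg\langle e^3,d^*(e^1\wedge e^2)\rangle$, which bounds
$m$. The equation $(dd^*+d^*d)e^3=m\,d^*(e^1\wedge e^2)$ then bounds $e^3$ in
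$C^1$.
\end{proof}

Thus the $e^i$ form a Maurer-Cartan coframe. Call a tensor field
\emph{invariant} if its components in this coframe are constant. For a tensor
field $P$, let $P_0$ be its $L^2$-orthogonal projection to the invariant
tensors, and put $P_1=P-P_0$ and $[P]=\|P_1\|$. Let $\partial P$ be the
gradient of its components. By (\ref{poin}), $[P]\le C\epsilon\|\partial P\|$.
Put
\[
\e=\theta^{-2}[W],\qquad
\mu=[h]+\|\partial h\|+[k]+[\lambda]+\|\nabla\lambda\|+\|\nabla^2\lambda\|.
\]
Then $\e\le C$. We will repeatedly use three observations. First, a smooth
algebraic expression in bounded tensors $P^a$ changes by $O(\sum[P^a])$ in
$L^2$ when each $P^a$ is replaced by $P^a_0$. Second, the connections of $h$
and $h_0$ differ by $O(|h_1|+|\partial h|)$. Third, integration by parts gives
$\|(\nabla P)_0\|\le C\|P\|$.

\begin{lemma}\label{ell}
If $\epsilon$ is small then
$\mu+\|\dot e^i\|+\|(\Ric_h)_0-\Ric_{h_0}\|\le C\epsilon\e$.
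\end{lemma}
\begin{proof}
The Bochner formula and the equations for $de^i$ and $d^*e^i$ give
\begin{equation}\label{boch}
\tfrac12\triangle h^{ij}=\Ric_h^{ij}+f^{ij}(h,\partial h),
\end{equation}
where $f^{ij}$ is a smooth function of its arguments and $m$. The same formula
for $h_0$ says that $\Ric^{ij}_{h_0}=-f^{ij}(h_0,0)$. By (\ref{gc}),
$[\Ric_h]\le C(\e+\mu)$. As $\triangle h^{ij}$ has average zero, we get
$\|\triangle h^{ij}\|\le C(\e+\mu)$. So
$[h]+\|\partial h\|\le C\epsilon(\e+\mu)$. Projecting (\ref{boch}) to the
invariant tensors gives $\|(\Ric_h)_0-\Ric_{h_0}\|\le C\mu$.

Regard $k_1$ as a $T^*X$-valued $1$-form. The Weitzenb\"ock formula gives
\[
\|\nabla k_1\|\le C(\|d^\nabla k_1\|+\|\dv k_1\|+\|k_1\|).
\]
Now $d^\nabla k$ is dual to $\pm W_{mag}$ and $\dv k=0$. Hence
$[d^\nabla k_1]+[\dv k_1]\le C(\e+\mu)$, while the invariant parts of
$d^\nabla k_1$ and $\dv k_1$ are $O(\|k_1\|)$. Thus
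$[k]\le C\epsilon(\e+\mu)$.

Since $\triangle\lambda=|k|^2\lambda+\dot\theta$, we have
$\|\triangle\lambda\|\le C([h]+[k]+[\lambda])$. By (\ref{poin}) and the
Bochner formula, the terms of $\mu$ involving $\lambda$ are at most
$C([h]+[k])$. In all, $\mu\le C\epsilon(\e+\mu)$, so $\mu\le C\epsilon\e$.

Differentiating $d^*\omega^i=0$ shows that
$\dot e^i+\lambda(\theta-2k)e^i$ is coclosed. The second term is within
$C\mu$ of an invariant form, and invariant $1$-forms are coclosed. So the
exact part of $\dot e^i$ has norm at most $C\mu$. If $e^i$ is harmonic then
$\dot e^i=d\xi^i$ with $\avg\xi^i=0$, and we are done. In the Heisenberg case,
$\dot e^3$ has no harmonic part, and it has the same coexact part as
$m(\xi^1e^2-\xi^2e^1)$. The latter has norm at most $C\epsilon\mu$.
\end{proof}

\subsection{The averaged equations}\label{s32}

View $h_0$ and $k_0$ as bilinear forms on the fixed Lie algebra dual to the
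$\omega^i$. Put
\[
\Sigma=\frac{h_0^{-1}k_0}{\Tr(h_0^{-1}k_0)},\qquad
\nu=1-(\text{largest eigenvalue of }\Sigma).
\]
In the Heisenberg case, let $z$ be an $h_0$-unit central vector. Let $n>0$ be
the length of the bracket of an orthonormal basis of $z^\perp$, divided by
$\Tr(h_0^{-1}k_0)$. Put $p=\langle\Sigma z,z\rangle$ and $y=|\Sigma z-pz|$.
For the torus, put $n=0$ and ignore the equations for $z$, $p$ and $\log n$.
We write $\Sigma$ and $z$ in an $h_0$-orthonormal frame that evolves by
$-\frac12h_0^{-1}\dot h_0$.

\begin{lemma}
Up to errors $O(\epsilon\e)$,
\begin{equation}\label{ode}
\begin{gathered}
|\Sigma|^2=1-\tfrac12n^2,\qquad ny=0,\qquad (\log\theta)'=-|\Sigma|^2,\\
\Sigma'=\tfrac12n^2(I-2zz^T-\Sigma),\qquad z'=\Sigma z-pz,\qquad
(\log n)'=2p-\tfrac12n^2 .
\end{gathered}
\end{equation}
Consequently, a.e.\ in $v$,
\begin{equation}\label{nu}
p'=2y^2-\tfrac12n^2(1+p)+O(\epsilon\e),\qquad
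\nu'\ge-\tfrac12n^2\nu-C\epsilon\e .
\end{equation}
\end{lemma}
\begin{proof}
Differentiate the orthogonality relations that define $P_0$, for $P=h$ or
$P=k$. This shows that the derivative of the coefficients of $P_0$ is
$(\dot P)_0+O([P]+\sum\|\dot e^i\|)$. Now project (\ref{ein}), with lapse
$\lambda$, and use Lemma \ref{ell}. We find that $(h_0,k_0)$ satisfies the
homogeneous constraint and evolution equations, with lapse $\theta^{-1}$, up
to $O(\epsilon\e)$.

In units where $\theta=1$, these equations give
$(h_0^{-1}k_0)'=-h_0^{-1}k_0-\Ric$, with $\Ric=\frac12n^2(2zz^T-I)$, and
$|\dv k_0|=ny$. The unnormalized structure constant is a fixed multiple of
$|Z|^2/\sqrt{\det h_0}$, for a fixed central vector $Z$. This gives
(\ref{ode}) and the formula for $p'$. Finally,
$(I-\Sigma)'\ge-\frac12n^2(I-\Sigma)-C\epsilon\e I$.
\end{proof}

The first equation in (\ref{ode}), with
$|\Sigma|^2\ge p^2+\frac12(1-p)^2$, gives $n^2\le(1-p)(1+3p)+O(\epsilon\e)$.
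Put
\[
\Phi=p-\sqrt{p^2+n^2/4}\le0 .
\]
Then $1+\Phi\ge\frac12(1+p)-O(\epsilon\e)\ge\frac14$. A direct calculation
from (\ref{ode}) and (\ref{nu}) gives
\begin{equation}\label{Phi}
\Phi'=-\tfrac12n^2(1+\Phi)+O(y^2+\epsilon\e).
\end{equation}

For an exact Taub-nil solution there are no errors and $y=0$. Then
(\ref{Phi}) gives $\int^\infty n^2\,dv<\infty$. Hence $n\to0$ and $\Sigma$
converges. As $|\Sigma|<1$, we have $\nu>0$, and by (\ref{nu}) its limit is
positive. This recovers the following known fact \cite{WE}.

\begin{lemma}\label{exc}
If $\E$ is exceptional then $\widetilde\E_s$ converges to a nonflat Kasner
solution as $s\to\infty$.
\end{lemma}

In general $y$ need not be small when $n$ is tiny, so $n$ can return to size
one many times. The next lemma says that such returns take a long time.

\begin{lemma}\label{vir}
Let $J$ be a compact interval on which $\nu\ge0$ and $\epsilon\e\le\eta$,
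where $\eta>0$ is a sufficiently small constant. Then
\[
\int_Jn^2\le C\left(1+\frac{1}{|\log\eta|}\int_J\nu+\eta^{1/2}|J|\right).
\]
\end{lemma}
\begin{proof}
We can assume that $n>0$. Put $\psi=\max(0,1+2\log n/|\log\eta|)$. It is
bounded, and $\psi n^2\ge\frac12n^2-\eta^{1/2}$. Where $\psi>0$ we have
$n>\eta^{1/2}$, and so $y^2\le C\eta$.

Let $p_-=\max(-p,0)$. If $p<0$ then $\Sigma$ has an eigenvalue at most $p$,
so $p_-^2+(1-\nu)^2\le|\Sigma|^2$. Thus $p_-^2\le2\nu+C\eta$. Since $\Phi\le0$
and $|\Phi|\le2p_-+\frac12n$, the equation for $\log n$ gives
\[
\psi'\Phi\le\frac{C}{|\log\eta|}|\Phi|(p_-+n^2+\eta)
\le\frac{C}{|\log\eta|}(\nu+n^2+\eta).
\]
With (\ref{Phi}), we obtain
\[
(\psi\Phi)'\le-\tfrac1{16}n^2+\frac{C}{|\log\eta|}(\nu+n^2)+C\eta^{1/2}.
\]
Absorb the second $n^2$-term and integrate.
\end{proof}

\subsection{Growth of the inhomogeneity}\label{s33}

Here $o(1)$ denotes a quantity that tends to zero with $\epsilon$, uniformly
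over flows satisfying (\ref{III}).

\begin{lemma}\label{cc}
We have $\|\Tr W_1\|\le C\epsilon\e$ and
$\avg\Tr(\Sigma W_1\overline W_1)\ge(\frac12\nu-o(1))\e^2$.
\end{lemma}
\begin{proof}
We have $[\Tr W_1]=[\Tr W_0]\le C\mu$ and
$\avg\Tr W_1=\avg\langle W_1,h_1\rangle$. This gives the first claim. The
Bianchi identity has the form $\dv W=k*W$. Hence $[\dv W_1]\le C\e$. The
invariant part of $\dv W_1$ is also $O(\e)$, so $\|\dv W_1\|\le C\e$.

Suppose that the second claim fails along a sequence of slices with
$\epsilon\to0$. We can assume that $\Sigma$ converges. Put $V=W_1/\e$, keeping
these frame components as we multiply lengths by $\epsilon^{-1/2}$. Lift to a
unit ball in a tangent space. In harmonic coordinates, the metric and the
coframe converge in $C^1$ to the Euclidean ones.

The diameter of $X$ is now $\epsilon^{1/2}$. Let $\varphi$ be a smooth
function supported in the ball of radius $\frac12$. By the bound on
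multiplicities, its pushforward to $X$ has gradient $O(1/\vol X)$. So for
functions $f$ on $X$,
\begin{equation}\label{equi}
\int\varphi f=\Big(\int\varphi\Big)\avg f+o(1)\avg|f|.
\end{equation}
The components of $V$ have averages $o(1)$. Hence $\varphi V$ is bounded in
$L^2(\R^3)$ and tends weakly to zero. Its Euclidean trace tends to zero in
$L^2$, and its Euclidean divergence tends to zero in $H^{-1}$. Its Fourier
transform therefore tends to zero in $L^2_{loc}$. It follows that this
transform is within $o(1)$, in $L^2$, of a field $A(\xi)$ of traceless
symmetric matrices with $A(\xi)\xi=0$.

A real traceless symmetric $2\times2$ matrix has scalar square. Hence
$\operatorname{Re}(A\overline A)$ is $\frac12|A|^2$ times the projection onto
$\xi^\perp$, and
\[
\Tr(\Sigma A\overline A)=\tfrac12|A|^2
\left(1-\frac{\langle\Sigma\xi,\xi\rangle}{|\xi|^2}\right)
\ge\tfrac12\nu|A|^2 .
\]
Plancherel's theorem and (\ref{equi}), applied to $\varphi^2$, give a
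contradiction.
\end{proof}

\begin{proposition}\label{grow}
We have
\[
(\e^2)'\ge(3\nu-2n^2-o(1))\e^2,\qquad
(\log\epsilon)'\le-\nu+\tfrac12n^2+o(1).
\]
\end{proposition}
\begin{proof}
Let ${\mathcal D}P=\dot P-\lambda(kP+Pk)$ be the time derivative in a
transported orthonormal frame. The Bianchi identities \cite{AM,WE} say that
${\mathcal D}W={\mathcal P}W$, where
\[
{\mathcal P}W=\pm i\lambda\curl W+\nabla\lambda*W+
\lambda\left(-2\theta W+\tfrac32(kW+Wk)-\Tr(kW)h\right).
\]
Thus ${\mathcal D}W_1={\mathcal P}W_1+({\mathcal P}-{\mathcal D})W_0$. By
Lemma \ref{ell}, the last term is within $C\epsilon\e$ of an invariant tensor.
Its $L^2$-inner product with $W_1$ is therefore $O(\epsilon\e^2)$.

The operator $\curl$ is formally self-adjoint on symmetric tensors, and $W_1$
is pointwise bounded. So the first two terms of ${\mathcal P}$ contribute
$O(\|\nabla\lambda\|\e)=O(\epsilon\e^2)$ to the derivative of $\|W_1\|^2$. The
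same bound holds for the variation of the normalized measure, for the trace
term, and for the error in replacing $(\lambda,k)$ by $(1,\Sigma)$. Hence
\[
\left(\|W_1\|^2\right)'=-4\e^2+6\avg\Tr(\Sigma W_1\overline W_1)
+O(\epsilon\e^2).
\]
Now use Lemma \ref{cc} and $(\log\theta^{-4})'=4-2n^2+o(1)$.

For the second inequality, the $C^{1/2}$-bound on $k$ implies that
$\lambda k=\Sigma+o(1)$ pointwise. So the logarithm of the length of any curve
has derivative at most $1-\nu+o(1)$. Add $(\log\theta)'$.
\end{proof}

\subsection{Proof of Theorem \ref{rigid}}

We will choose $\delta$, then $\epsilon_*$, then $\epsilon_0$, each small in
terms of the preceding ones. The constants $C$ do not depend on these choices.
At the given time $v_0$ we have $\nu\ge\nu_0/2$ and $\epsilon\le C\epsilon_0$.

Let $J=[v_0,v_1]$ be an interval on which $\nu\ge\delta$ and
$\epsilon\le\epsilon_*$. Lemma \ref{vir}, with $\eta=C\epsilon_*$, gives
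$\int_{J'}n^2\le C+\frac14\int_{J'}\nu$ on each subinterval $J'$. We can
assume that the terms $o(1)$ in Proposition \ref{grow} are at most $\delta/4$.
Integrating, and using $\e(v_1)\le C$, we get for $v\in J$ that
\begin{equation}\label{two}
\epsilon(v)\le C\epsilon_0\exp\Big(-\tfrac12\int_{v_0}^v\nu\Big),\qquad
\e(v)\le C\exp\Big(-\int_v^{v_1}\nu\Big).
\end{equation}

Put $\Lambda=\int_J\nu$. By (\ref{two}), we have $\epsilon\e\le\eta$ on all of
$J$, now with $\eta=C\epsilon_0e^{-\Lambda/2}$. For small $\epsilon_0$, we
have $|\log\eta|\ge\Lambda/2$ and
$\eta^{1/2}|J|\le\eta^{1/2}\Lambda/\delta\le C\epsilon_0^{1/2}/\delta\le1$. A
second application of Lemma \ref{vir} gives $\int_Jn^2\le C_1$, where $C_1$
depends only on $C_0$ and $X$. By (\ref{nu}),
\[
\nu\ge\tfrac12e^{-C_1}\nu_0-C\epsilon_0/\delta\qquad\text{on }J.
\]
Take $\delta=\frac18e^{-C_1}\nu_0$. For small $\epsilon_0$, it follows that
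$\nu\ge2\delta$ and $\epsilon\le\epsilon_*/2$ on $J$. By continuity, $v_1$ can
be taken arbitrarily large.

Letting $v_1\to\infty$ in (\ref{two}) gives $\e(v)=0$ for all $v\ge v_0$. By
Lemma \ref{ell}, $h$ and $k$ are invariant. So the lifted flow is a Taub-nil
solution, or a Kasner solution with $\nu>0$. This also holds before time
$v_0$, by uniqueness for the Cauchy problem and uniqueness of compact CMC
slices. \qed

\begin{corollary}\label{dzero}
Let $\E$ be type-III and let $\F=\lim\E_{s_i}$, where $s_i\to\infty$ and
$s_i^{-1}\diam(X,h(s_i))\to0$. Then $\F$ has Kasner type. If $\E$ is not
exceptional then $\F$ has Taub-flat type.
\end{corollary}
\begin{proof}
The slices of $\F$ are locally left-invariant metrics on $\R^3$ or $Nil$. So
$|k|^2=\theta^2+R_h\le\theta^2$, with strict inequality for $Nil$. If $\theta$
is an eigenvalue of $k$ at $u=1$ then the slice is flat and $k$ has rank one.
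These are Taub-flat data. Otherwise Theorem \ref{rigid} applies to $\E$ at
time $s_i$, for large $i$, and we use Lemma \ref{exc}.
\end{proof}

\section{One dimensional orbit space}\label{s4}

In this section we prove the following result.

\begin{proposition}\label{done}
If $\F\in\Omega$ has $d=1$ then it has no axes and has Taub-flat type.
\end{proposition}

After writing the equations in a null frame, we rule out axes in Subsection
\ref{s42}. Subsections \ref{s43} and \ref{s44} treat vanishing and
nonvanishing twist. From now on, constants may depend on $\E$ and $D$.

\subsection{The reduced equations}

Let $S$ be the unit tangent vector to the slices of $B$ and let $ds$ be
arclength. Put $D_\pm=T\pm S$ and $f_\pm=D_\pm f$, and similarly for the
components of a $1$-form. With $\kappa=k(S,S)$ and $a=S\log L$, we have
\begin{equation}\label{null}
\dv D_\pm=\kappa\pm a,\qquad\nabla_{D_\pm}D_\pm=(\kappa\pm a)D_\pm,\qquad
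\Box f=-\dv(f_\pm D_\mp).
\end{equation}
If the slices are circles then
$\frac{d}{du}\int f\,ds=\int\dv(fD_\pm)L\,ds$. Put
\[
R=e^r=\sqrt{\det G},\qquad q^2=\tfrac12|F(T,S)|_G^2,\qquad
m_\pm=\tfrac14\Tr\left((G^{-1}G_\pm)^2\right)\ge\tfrac12r_\pm^2 .
\]
The trace of the first equation in \cite[(A.3)]{L18} is $\Box R=-q^2R$. The
null components of the third are $\nabla^2r(D_\pm,D_\pm)=-m_\pm$. Thus
\begin{equation}\label{r}
\dv(r_\pm D_\mp)=q^2-r_+r_-,\qquad D_\pm r_\pm=(\kappa\pm a)r_\pm-m_\pm .
\end{equation}
Subtracting gives the constraints
\begin{equation}\label{con}
\pm2Sr_\pm=(2\kappa+r_\mp)r_\pm-m_\pm-q^2 .
\end{equation}
The right-hand sides are continuous, so such transport equations hold along
every integral curve, and not only almost everywhere. The twist covector
${\mathfrak c}=R\,G(F(T,S),\cdot)$ is a parallel section of $\n^*$
\cite[(A.23)]{L18}. Hence $q$ vanishes everywhere or nowhere.

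\subsection{Absence of axes}\label{s42}

\begin{lemma}
No element of $\Omega$ has an axis.
\end{lemma}
\begin{proof}
Suppose otherwise. By (F1), $O$ is an interval. After doubling across a
reflection point, if there is one, both endpoints are axes. The function $R$
is the norm of the wedge product of a parallel basis of $\n$. It is $C^1$ up
to the endpoints and vanishes there. Write $SR=\alpha_0(u)>0$ at the left
endpoint and $SR=-\alpha_1(u)<0$ at the right one. As $|F(T,S)|_G\le2|k|$, the
twist covector tends to zero at an axis. Hence $q=0$ and $\dv(R_+D_-)=0$.

We claim that $|R_+|\le C\alpha_j$ on each slice, for $j=0,1$. We can take
$u=1$ and change the basis of $\n$, which multiplies $R$ by a constant. At a
point of the $j$-th axis, choose a basis with $Y_1=0$, with $\nabla Y_1$ a
unit speed rotation, and with $|Y_2|=1$. Since the fields commute, $Y_2$ is
tangent to the axis and $\nabla Y_2$ is a multiple of $\nabla Y_1$. So we can
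assume that $\nabla Y_2=0$ there. Then $\alpha_j=1$. The equation
$\nabla^2Y=\Rm_h*Y$ and the diameter bound control $Y_i$ and $\nabla Y_i$ on
the whole slice. With the bound on $k$, this proves the claim. In particular,
$\alpha_0\asymp\alpha_1$.

The positive and negative parts of $R_+$ satisfy the same conservation law as
$R_+$. Since $R_+$ equals $\alpha_0$ and $-\alpha_1$ at the endpoints,
\[
\frac{d}{du}\int\max(R_+,0)\,ds=-L\alpha_0,\qquad
\frac{d}{du}\int\max(-R_+,0)\,ds=L\alpha_1 .
\]
Integrate the first equation over $(u,\infty)$ and the second over $(0,u)$. We
obtain
\[
\int_0^\infty\alpha_0\le C\int|R_+|\,ds\le Cu\,\alpha_0(u)
\]
for every $u$. Thus $\alpha_0$ is integrable and is bounded below by a
positive multiple of $1/u$, which is impossible.
\end{proof}

\begin{corollary}\label{kill}
For all $\F\in\Omega$ and all local sections $Y$ of $\n$, we have
$|\nabla Y|\le Cu^{-1}|Y|$.
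\end{corollary}
\begin{proof}
Otherwise, after rescaling, there are $\F_i$ and $Y_i$ with $|\nabla Y_i|=1$
and $|Y_i|\to0$ at points of the time-$1$ slices. By (F3), a limit has an
axis.
\end{proof}

Together with (\ref{bounds}), this bounds $u\,G^{-1/2}(dG)G^{-1/2}$ and
$u|F|_G$, in any dimension $d\in\{1,2\}$.

In the rest of this section we pass to a cover of degree at most four, so that
$O$ is a circle and the holonomy of $\n$ has determinant one. Put
\[
Q(u)=\int Tr\,ds=\int r_\pm\,ds .
\]

\begin{lemma}\label{sign}
On each slice, either $r_+$ and $r_-$ are everywhere positive, or $dG=0$ and
$q=0$.
\end{lemma}
\begin{proof}
View (\ref{con}) as a linear ODE for $r_\pm$, with the nonpositive source
$-m_\pm-q^2$. If $r_\pm$ has a zero then going once around the circle shows
that the source and $r_\pm$ vanish identically. Since $r_+$ and $r_-$ have the
same integral, it remains to exclude the case when both are negative. In that
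case, dividing (\ref{con}) by $r_+$ and integrating gives
$2\int\kappa\,ds+Q\le\frac12Q$. Then
$\int\theta\,ds=\int\kappa\,ds+Q\le\frac34Q<0$, a contradiction.
\end{proof}

We will recognize the Taub-flat solution as follows. Suppose that every slice
is flat, with $k$ parallel of rank one. Then $|k|=\theta$, so $L=\frac13$ by
(\ref{ein}) and the maximum principle. The evolution equation says that
$uh^{-1}k$ is independent of $u$, so the flow has Taub-flat type.

\subsection{Vanishing twist}\label{s43}

\begin{lemma}\label{gowdy}
If $q=0$ then $dG=0$ everywhere, and $\F$ has Taub-flat type.
\end{lemma}
\begin{proof}
By (\ref{r}) and Lemma \ref{sign}, $Q\ge0$ and
$\frac{dQ}{du}=-\int r_+r_-L\,ds\le0$. The quantity $Q$ is scale invariant. By
Corollary \ref{kill}, it is at most $Cu^{-1}\operatorname{length}(O)\le C$.

If $Q$ is not identically zero then it has a positive limit as $u\to0$. By
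(F3), a past limit has $d=1$ and $q=0$, and its $Q$ is a positive constant.
Lemma \ref{sign} then gives $r_\pm>0$ for the past limit, so its $Q$ is
strictly decreasing. This contradiction shows that $Q=0$, and hence $dG=0$.
The slices are flat and $k=\theta\,ds^2$.
\end{proof}

\subsection{Nonvanishing twist}\label{s44}

Now suppose that $q>0$, so that $r_\pm>0$. Since the holonomy preserves
${\mathfrak c}$ and an area form, the kernel of ${\mathfrak c}$ is spanned by
a parallel section $Z$. It is orthogonal to $F(T,S)$. Locally write
$Z=\partial_{x^1}$ and
\[
G=e^{2U}(dx^1+b\,dx^2)^2+R^2e^{-2U}(dx^2)^2,\qquad
\beta=\tfrac12e^{2U}R^{-1}db .
\]
The function $U$ and the $1$-form $\beta$ are globally defined. The first
equation in \cite[(A.3)]{L18}, applied to $Z$, has no $F$-term and says that
$RG^{-1}(dG)Z$ is divergence free. With the definition of $\beta$, this gives
\[
\dv(R\,dU)=2R\,g(\beta,\beta),\qquad\dv(e^{2U}\beta)=0,\qquad
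d(Re^{-2U}\beta)=0 .
\]
By (\ref{null}), these equations become
\begin{align*}
\dv(U_\pm D_\mp)&=-\tfrac12(r_+U_-+r_-U_+)+2\beta_+\beta_-,\\
\dv(\beta_\pm D_\mp)&=-2U_\pm\beta_\mp-\tfrac12(r_\mp\beta_\pm-r_\pm\beta_\mp).
\end{align*}
In terms of $z_\pm=U_\pm\pm i\beta_\pm$, they read
\begin{equation}\label{z}
\dv(z_\pm D_\mp)=-\tfrac12(r_\mp z_\pm+r_\pm z_\mp)\mp2i\beta_\mp z_\pm .
\end{equation}
We also have $m_\pm=r_\pm^2-2r_\pm U_\pm+2|z_\pm|^2$, and $q^2$ is a constant
times $e^{2U}R^{-4}$. So by (\ref{r}), the scale invariant function
$f=q^2/(r_+r_-)$ satisfies
\begin{equation}\label{f}
D_\pm\log f=-(2+f)r_\pm+2|z_\pm|^2/r_\pm .
\end{equation}

Define the scale invariant quantity
\[
{\mathcal L}(u)=\int(|z_+|+|z_-|)\,ds\le Cu^{-1}\operatorname{length}(O)\le C.
\]
Almost everywhere on $\{z_\pm=0\}$, the left-hand side of (\ref{z}) vanishes,
and hence so does $z_\mp$. Where neither function vanishes, let $\vartheta$ be
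the angle between $z_+$ and $z_-$. Then (\ref{z}) gives
\begin{equation}\label{L}
\frac{d{\mathcal L}}{du}=-\frac12\int_{\{z_+z_-\neq0\}}
(r_-|z_+|+r_+|z_-|)(1+\cos\vartheta)L\,ds\le0 .
\end{equation}

\begin{lemma}
We have ${\mathcal L}=0$.
\end{lemma}
\begin{proof}
If not, ${\mathcal L}$ has a positive limit as $u\to0$. Replace $\F$ by a past
limit, together with the limit of the normalized fields $Z$. It has $d=1$, and
${\mathcal L}$ is a positive constant. By Lemma \ref{gowdy}, it still has
$q>0$.

We claim that $ur_\pm\ge c>0$. Otherwise some limit of rescalings has the same
positive value of ${\mathcal L}$, and has a point where $r_+r_-=0$. By Lemma
\ref{sign}, ${\mathcal L}$ vanishes on that slice, which is a contradiction.
In particular, $f$ is bounded.

By (\ref{L}), $\cos\vartheta=-1$ wherever $z_+z_-\ne0$. So
$\operatorname{Re}(z_+\overline z_-)\le0$ everywhere, and (\ref{z}) gives
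$D_-|z_+|^2\ge-Cu^{-1}|z_+|^2$. Suppose that $z_+$ vanishes at a point. Then
it vanishes on the whole past-directed integral curve of $D_-$ from that
point, and by (\ref{z}) so does $z_-$. On this curve, (\ref{f}) gives
$D_-\log f\le-2c/u$. Hence $f\to\infty$ as $u\to0$, which is impossible. Thus
$z_+$ has no zeros, and likewise $z_-$.

We can now write $z_\pm=\pm|z_\pm|e^{i\phi}$, so that
$\beta_\pm=|z_\pm|\sin\phi$. Dividing (\ref{z}) by $z_\pm$ and taking
imaginary parts gives $D_\pm\phi=\pm2\beta_\pm$. Therefore
\[
S\cos\phi=-(|z_+|+|z_-|)\sin^2\phi,\qquad 2SU=(|z_+|+|z_-|)\cos\phi .
\]
On a circle, the first equation forces $\sin\phi=0$. The second then says that
$SU$ has no zeros, which is a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{done}]
It remains to treat the case $q>0$. We now know that $U$ is constant and
$\beta=0$. As $F(T,S)$ is orthogonal to $Z$, the field $Z$ is parallel in the
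spacetime. So $k(Z,\cdot)=0$, and a slice has the local form
$ds^2+(dx^1)^2+R^2(dx^2)^2$.

Put $\kappa_2=Tr=\theta-\kappa$. On $Z^\perp$, the tensor $k$ has diagonal
entries $\kappa,\kappa_2$ and off-diagonal entry $\pm q/\sqrt2$. Since
$m_\pm=r_\pm^2$, the equations (\ref{con}) become
\[
S\kappa_2=(\kappa-\kappa_2)Sr,\qquad
R^{-1}S^2R=\kappa\kappa_2-\tfrac12q^2 .
\]
By the first, $(\kappa-\kappa_2)R^2$ is constant on the slice, as is $qR^2$.
The second becomes $R^{-1}S^2R=\frac14\theta^2-c_1R^{-4}$, with $c_1>0$.
Comparing the maximum and the minimum of $R$ shows that $R$ is constant on the
slice. Thus the slice is flat, and $k$ is parallel of rank one.
\end{proof}

\section{Two dimensional orbit space}\label{s5}

In this section we prove the following result.

\begin{proposition}\label{dtwo}
If $\F\in\Omega$ has $d=2$ then it has Bianchi-III flat type.
\end{proposition}

Subsection \ref{s51} shows that the conformally changed metric on $B$ expands
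at a definite rate. In Subsection \ref{s52} we use this to construct a time
function that obeys a comparison inequality. Its flux through the given slices
is the monotonic quantity of Subsection \ref{s53}. Local arguments take place
in orbifold charts.

Let $Z$ generate $\n$. By (F2), $\gamma=\log|Z|$ is globally defined, up to an
additive constant. Put $\hg=e^{2\gamma}g$ and
$\varpi=e^{2\gamma}\,\widehat{*}F$. Hats will refer to $\hg$. The reduced
equations give
\begin{equation}\label{ricg}
(\Ric_g-\nabla^2\gamma-d\gamma\otimes d\gamma)(V,V)
=\tfrac12e^{2\gamma}g(i_VF,i_VF),
\end{equation}
which is nonnegative for timelike $V$. They also give (see \cite{CB})
\begin{equation}\label{wm}
\widehat\Ric=2\,d\gamma\otimes d\gamma+\tfrac12\varpi\otimes\varpi,\qquad
\widehat\Box\gamma=-\tfrac12\hg(\varpi,\varpi).
\end{equation}
Let $O_u$ be the time-$u$ slice of $B$, and put
$\rho(u)=u\max_{O_u}e^\gamma$. By Corollary \ref{kill} and the diameter bound,
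$ue^\gamma\asymp\rho(u)$ on $O_u$, and $|\frac{d}{du}\log\rho|\le C/u$.

To use geodesics, we smooth the fields as in \cite[Section 4]{Graf}.

\begin{lemma}\label{smooth}
Let $w$ be a collection of $C^1\cap W^{2,p}_{loc}$ tensor fields. Let
$P(w)=a(w)\partial^2w+b(w,\partial w)$ be a tensorial operator with smooth
coefficients. If $P(w)$ is continuous then there are smooth $w_\delta$ with
$w_\delta\to w$ in $C^1_{loc}$ and $P(w_\delta)\to P(w)$ in $C^0_{loc}$.
\end{lemma}
\begin{proof}
In a chart, convolve with a radial kernel at scale $\delta$. Then
$w_\delta-w=O(\delta)$ and $\partial^2w_\delta=o(\delta^{-1})$, so we can
replace $a(w_\delta)$ by $a(w)$. Since $a(w)$ is $C^1$ and $\partial w$ is
continuous, Friedrichs' lemma shows that
$a(w)\partial^2w_\delta-(a(w)\partial^2w)_\delta\to0$ uniformly. Patch with a
partition of unity. The terms that differentiate the partition tend to zero,
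by the $C^1$-convergence.
\end{proof}

The lemma applies to the left-hand side of (\ref{ricg}) and to
$\widehat\Ric$. For a unit speed timelike geodesic $c$, let
$\Gamma=-g(\dot c,T)$ be its tilt. By (\ref{bounds}),
\begin{equation}\label{tilt}
\left|\frac{d\log\Gamma}{du}\right|\le\frac Cu .
\end{equation}
By Corollary \ref{kill}, the same holds for $\hg$ and $\widehat T$. It also
holds for the smoothed metrics, on any fixed slab $a\le u\le b$, once $\delta$
is small. In particular, geodesics orthogonal to $O_a$ have tilt bounded
independently of $\delta$. So the curvature inequalities hold along them with
errors $o(1)$ as $\delta\to0$.

\subsection{Expansion of the reduced metric}\label{s51}

\begin{lemma}\label{exp}
If $a\le b$ then $\rho(a)\le C(a/b)^{5/8}\rho(b)$.
\end{lemma}
\begin{proof}
Smooth $(g,\gamma)$. Take a longest timelike geodesic from $O_a$ to $O_{b'}$,
where $b'/b$ is a large constant, with arclength parameter $\sigma$. It
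maximizes the distance from $O_a$ to each of its points. Since $L\asymp1$, we
have $\sigma\asymp u-a$. The second variation formula and (\ref{ricg}) give,
for compactly supported $\psi$,
\[
\int(\gamma_{\sigma\sigma}+\gamma_\sigma^2)\psi^2\,d\sigma
\le2\int\psi_\sigma^2\,d\sigma+o(1).
\]
Put $x=\log\sigma$ and $\psi=\sigma^{1/2}\zeta(x)$. After an integration by
parts,
\[
\int(\gamma_x^2\zeta^2-\gamma_x\zeta^2-2\gamma_x\zeta\zeta_x)\,dx
\le\int(\tfrac12\zeta^2+2\zeta_x^2)\,dx+o(1).
\]
Using $(\gamma_x\zeta+\frac12\zeta-\zeta_x)^2\ge0$, we obtain
\[
\int\gamma\,(\zeta^2)_x\,dx=-\int\gamma_x\zeta^2\,dx
\le\int(\tfrac38\zeta^2+\tfrac32\zeta_x^2)\,dx+o(1).
\]
Let $\zeta$ be one on $[\log a,\log b]$, and decay linearly to zero on the
adjacent unit intervals. On its support, $u\asymp\sigma$. Hence
$\log\frac{\rho(a)}{a}-\log\frac{\rho(b)}{b}\le\frac38\log\frac ba+C$.
\end{proof}

\subsection{A comparison time function}\label{s52}

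\begin{definition}
Let $\tau$ be a locally Lipschitz function on $B$ and put
$N=-\widehat\nabla\tau$. We call $\tau$ admissible, with constant $\Lambda$,
if
\begin{enumerate}
\item $\Lambda^{-1}\rho(u)\le\tau\le\Lambda\rho(u)$;
\item almost everywhere, $N$ is a future-directed $\hg$-unit timelike vector
with $-\hg(N,\widehat T)\le\Lambda$; and
\item $\widehat\dv N\le2/\tau$ as distributions.
\end{enumerate}
\end{definition}

By Lemma \ref{exp}, an admissible function is a proper map onto $(0,\infty)$.

\begin{lemma}\label{closed}
Suppose that $\hg_i\to\hg$ in $C^1_{loc}$ and $\rho_i\to\rho$ in $C^0_{loc}$.
Suppose that on each compact set, for large $i$, the function $\tau_i$
satisfies (1) and (2) with constant $\Lambda$, and (3) up to an error $o(1)$.
Then a subsequence converges locally uniformly to an admissible function, with
$N_i\to N$ weak-$*$ in $L^\infty_{loc}$.
\end{lemma}
\begin{proof}
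The $\tau_i$ are locally uniformly Lipschitz. Every condition passes to the
limit, except possibly that $N$ has unit length, i.e.\ that $N\tau=1$. The
measures $\widehat\dv N_i$ are bounded above and the $N_i$ are bounded, so
these measures have locally bounded total variation. As $\tau_i\to\tau$
uniformly, for any test function $\varphi$ we can pass to the limit in
\[
\int\varphi=\int\varphi\,N_i\tau_i=-\int\tau_i\,\widehat\dv(\varphi N_i).
\]
This gives $N\tau=1$.
\end{proof}

\begin{proposition}
There is an admissible function on $B$.
\end{proposition}
\begin{proof}
Smooth $\hg$ on a slab $a\le u\le b$. Let $\tau$ be the Lorentzian distance
from $O_a$. Comparison with the normal curves gives
$\tau\asymp\int_a^u\rho(u')\,du'/u'$. By Lemma \ref{exp}, we have
$\tau\le C\rho(u)$ everywhere, and $\tau\ge c\rho(u)$ when $u\ge2a$. The
constants do not depend on $a$ or $b$.

By Lemma \ref{exp} again, there is a constant $M\ge2$ with
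$C\rho(u/M)\le\frac12c\rho(u)$ for all $u$. Consider a maximizing geodesic
from $O_a$ to a point at time $u\ge Ma$. Its part between times $u/M$ and $u$
has length at least $\frac12c\rho(u)$. That length is at most a constant times
$\rho(u)/\min\Gamma$. So $\Gamma$ is uniformly bounded at some point of this
part, and by (\ref{tilt}) also at the endpoint. This gives (2) for $u\ge Ma$.

Almost every point lies on a unique maximizing geodesic, before its cut point.
Let ${\mathcal J}$ be the Jacobian of the normal exponential map. Since
$\widehat\Ric\ge0$, the Raychaudhuri equation gives
$\partial_\tau\log{\mathcal J}\le2/\tau+o(1)$. For a test function
$\varphi\ge0$, integrate $(\partial_\tau\varphi){\mathcal J}$ by parts along
each geodesic. The boundary term at the cut point is nonnegative, so
\[
\int N\varphi\ge-\int\varphi\,(2/\tau+o(1)).
\]
This is (3), up to $o(1)$. Let $a\to0$ and $b\to\infty$, with $\delta\to0$
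sufficiently quickly, and apply Lemma \ref{closed}.
\end{proof}

\subsection{Monotonicity}\label{s53}

Fix a smooth nondecreasing function $\varphi$ that is zero on $(0,1]$ and one
on $[2,\infty)$. For an admissible $\tau$ and $s>0$, put
\[
{\mathcal A}(s)=\int_B\tau^{-2}\,N\big(\varphi(u/s)\big)\,\widehat\dvol .
\]
It is unchanged if $\hg$ and $\tau$ are rescaled together. Since
$\widehat\dv(\tau^{-2}N)\le0$, it is nonincreasing in $s$. By (1) and (2),
\begin{equation}\label{area}
{\mathcal A}(s)\asymp s^{-2}\area(O_s),
\end{equation}
with the area measured by $g$. The curvature of $O_s$ is at least $-Cs^{-2}$,
by O'Neill's formula. The Gauss-Bonnet theorem and volume comparison give
\begin{equation}\label{gb}
-c\,\chi(O)\le s^{-2}\area(O_s)\le C,
\end{equation}
where $\chi$ is the orbifold Euler characteristic.

\begin{lemma}\label{cone}
If ${\mathcal A}$ is constant then $\F$ has Bianchi-III flat type, and
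${\mathcal A}=-2\pi\chi(O)>0$.
\end{lemma}
\begin{proof}
The measure $\widehat\dv(\tau^{-2}N)$ vanishes, so $\widehat\dv N=2/\tau$. We
first improve the regularity of $\tau$, using an idea from \cite{BGMOS}. For a
timelike covector $\xi$, put $\Xi(\xi)=-\xi^\sharp/\hg(\xi,\xi)$. Then
$\widehat\dv\,\Xi(d\tau)=-2/\tau$. At a unit covector, the derivative of $\Xi$
is $\hg^{-1}+2\xi^\sharp\otimes\xi^\sharp$, which is positive definite. In a
small chart, $d\tau$ lies in a compact convex set of timelike covectors, by
(2). So the difference quotients of $\tau$ solve uniformly elliptic equations
in divergence form, with bounded data. The energy and De Giorgi-Nash estimates
give $\tau\in W^{2,2}_{loc}\cap C^{1,\alpha_0}_{loc}$ for some $\alpha_0>0$.
Schauder and $L^p$ estimates then give $\tau\in W^{3,p}_{loc}$ \cite{GT}.

Hence the Raychaudhuri equation holds almost everywhere. Write
$(\widehat\nabla N)^0$ for the traceless part of $\widehat\nabla N$ on
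$N^\perp$. Then
\[
-\frac{2}{\tau^2}=N(\widehat\dv N)
=-\frac{2}{\tau^2}-|(\widehat\nabla N)^0|^2-\widehat\Ric(N,N).
\]
Thus $(\widehat\nabla N)^0=0$ and, by (\ref{wm}), $N\gamma=\varpi(N)=0$. In
particular, $d\gamma$ and $\varpi$ are spacelike or zero. Multiply the wave
equation in (\ref{wm}) by a nonnegative compactly supported function of
$\tau$, and integrate. Since $N\gamma=0$, we get $\varpi=0$. Doing the same
with an extra factor of $\gamma$ gives $d\gamma=0$. We normalize so that
$\gamma=0$.

Now $F=0$, and $g=\hg$ is Ricci-flat, hence flat. Since $\widehat\nabla N$ is
$\tau^{-1}$ times the identity on $N^\perp$, we have
$g=-d\tau^2+\tau^2h_{hyp}$ for a hyperbolic metric $h_{hyp}$. At a critical
point of $\tau|_{O_u}$, the Laplacian of this function is $\theta-2/\tau$.
Looking at its maximum and minimum gives
$2/\min\tau\le\theta\le2/\max\tau$. So $\tau=\frac23u$, and $\F$ has
Bianchi-III flat type. Finally, ${\mathcal A}$ is the area of $h_{hyp}$.
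\end{proof}

\begin{proof}[Proof of Proposition \ref{dtwo}]
Choose an admissible function for $\F$. By monotonicity, (\ref{area}) and
(\ref{gb}), ${\mathcal A}(s)$ has a finite positive limit ${\mathcal A}_-$ as
$s\to0$. By (\ref{area}) and (F3), a past limit has an orbit space
diffeomorphic to $O$. By Lemma \ref{closed}, it has an admissible function for
which ${\mathcal A}$ is identically ${\mathcal A}_-$. Lemma \ref{cone} gives
${\mathcal A}_-=-2\pi\chi(O)$, so $\chi(O)<0$.

By (\ref{gb}), the limit ${\mathcal A}_+$ of ${\mathcal A}(s)$ as
$s\to\infty$ is therefore positive too. The same argument, applied to a future
limit, gives ${\mathcal A}_+=-2\pi\chi(O)$. Hence ${\mathcal A}$ is constant
for $\F$ itself, and Lemma \ref{cone} applies.
\end{proof}

\section{Convergence}\label{s6}

We now assemble the preceding results.

\begin{proof}[Proof of Theorem \ref{main}]
By (\ref{diam}), every limit $\F$ of $\E_{s_i}$ with $s_i\to\infty$ lies in
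$\Omega$. There are three cases.

If $d=3$ then $X$ is hyperbolic and $\F$ has Milne type, by (F4).

If $d=2$ then $\F$ has Bianchi-III flat type, by Proposition \ref{dtwo}. By
(F2), $X$ is Seifert fibered over a hyperbolic orbifold. So it has Thurston
type $H^2\times\R$ or $\widetilde{\SL(2,\R)}$.

If $d\le1$ then $X$ is finitely covered by a torus bundle over a circle. For
$d=1$ this follows from (F2) and the absence of axes, and for $d=0$ from
\cite{Gro}. So $X$ has Thurston type $\R^3$, $Nil$ or $Sol$. If $\E$ is not
exceptional then $\F$ has Taub-flat type, by Proposition \ref{done} and
Corollary \ref{dzero}.

In each case $X$ is aspherical. A closed three-manifold has at most one
Thurston type \cite{Sc}, so the same case occurs for every sequence $s_i$.
Thus if $\E$ is not exceptional then all groupoid limits have the type of one
fixed model. For aspherical $X$, such groupoid convergence implies pointed
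convergence of the universal covers to the model; this is the argument of
\cite[Section 6.2]{L10}, as applied in \cite[Subsections 3.2--3.4]{L18}. The
models are spatially homogeneous, so basepoints play no role. Since every
sequence has a subsequence with the same limit, $\widetilde\E_s$ converges.
The exceptional flows are covered by Lemma \ref{exc}.
\end{proof}

\begin{corollary}
Under (\ref{III}) and (\ref{diam}), the lapse converges uniformly to a
constant $L_\infty$, and $\log\vol(X,h(t))/\log t\to3L_\infty$. We have
$3L_\infty=3$ for type $H^3$, $3L_\infty=2$ for types $H^2\times\R$ and
$\widetilde{\SL(2,\R)}$, and $3L_\infty=1$ for types $\R^3$, $Nil$ and $Sol$.
\end{corollary}
\begin{proof}
The lapse converges to that of the model, and
$d\log\vol/d\log t=3\avg L$.
\end{proof}

\begin{remark}\label{long}
Sections \ref{s2}--\ref{s5} use the diameter bound only for the limit flows.
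Suppose that $\E$ is type-III and that (\ref{diam}) holds on intervals
$[s_i/\Lambda_i,s_i\Lambda_i]$, with $s_i\to\infty$ and $\Lambda_i\to\infty$.
Then all limits of $\E_{s_i}$ lie in $\Omega$. So the topological conclusions
of Theorem \ref{main} still hold, and $\widetilde\E_{s_i}$ converges to the
stated model. We do not know whether a type-III flow on a manifold with a
single Thurston type must satisfy (\ref{diam}).
\end{remark}

\end{document}
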